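\documentclass[12pt,letterpaper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\Ext}{Ext}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Betti numbers of compact complex threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about the topology of compact complex manifolds of dimension three. We consider the \emph{construction problem} for their Betti numbers, which asks for the list of all triples $(b_1,b_2,b_3)$ that occur. We solve this problem for threefolds with $b_2>0$.

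The model for such a result is the theorem of Taubes \cite{Tau92} that every finitely presented group is the fundamental group of a compact complex threefold. Behind both statements is Yau's question \cite[Problem 52]{Yau93} of whether every closed almost complex manifold of real dimension at least six has a complex structure. The analogue for open manifolds has recently been answered affirmatively \cite{GLA26}.

Let us recall what a positive answer to Yau's question would predict. If $X$ is a closed connected oriented $6$-manifold, then Poincar\'e duality gives $b_j=b_{6-j}$ and forces $b_3$ to be even. Subject to these conditions, all Betti numbers are realized by connected sums of copies of $S^1\times S^5$, $S^2\times S^4$ and $S^3\times S^3$. These manifolds are spin, and so they are almost complex \cite{Wal66}. Complex threefolds should therefore satisfy no further condition.

When $b_1=0$ there is a large supply of examples; see for instance \cite{OV95}\cite{Kol91}\cite{LT96}\cite{GP04}. When $b_1$ is large, however, the familiar constructions force another Betti number to be large as well. A compact K\"ahler threefold has $b_1\leq b_3$ by the hard Lefschetz theorem. Twistor spaces, including those of Taubes, have $b_3=2b_1$, and so do Nori's Schottky quotients of domains in $\PP^3$ \cite{Nor86}. The product of a curve and a Hopf surface has $b_2=b_1$. We know of no earlier sequence of threefolds in which $b_1$ is unbounded while $b_2$ and $b_3$ stay bounded.

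Our main result shows that the three numbers are independent.

\begin{thm}
\label{thm:main}
Let $k,l\geq 0$ and $m\geq 1$ be integers, and let $T$ be a finite abelian group that can be generated by $k$ elements. Then there is a compact complex threefold $X$ such that:
\begin{enumerate}
\item The group $\pi_1(X)$ is free of rank $k$.
\item We have $H_2(X,\Z)\simeq\Z^m\oplus T$ and $b_3(X)=2l$.
\item The class $c_1(X)\in H^2(X,\Z)$ is not torsion.
\end{enumerate}
\end{thm}

Duality and the universal coefficient theorem then determine all of the integral homology of $X$. Since (iii) can only hold when $b_2>0$, we obtain an exact classification:

\begin{cor}
\label{cor:main}
A triple $(b_1,b_2,b_3)$ of nonnegative integers consists of the Betti numbers of a compact complex threefold with non-torsion first Chern class if and only if $b_2\geq 1$ and $b_3$ is even.
\end{cor}

The Dolbeault cohomology of these threefolds is as small as their topology permits.

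\begin{thm}
\label{thm:hodge}
The threefold in Theorem~\ref{thm:main} can be chosen so that its Fr\"olicher spectral sequence degenerates at $E_1$ and its Hodge numbers $h^{p,q}=\dim H^q(X,\Omega^p_X)$ are
\[
\begin{array}{c|cccc}
 & p=0&p=1&p=2&p=3\\ \hline
q=0&1&0&0&0\\
q=1&k&m&l&0\\
q=2&0&l&m&k\\
q=3&0&0&0&1
\end{array}
\]
\end{thm}

Next we turn to universal inequalities. For K\"ahler manifolds these, and the construction problem, were studied by Kotschick--Schreieder \cite{KS13} and Schreieder \cite{Sch15}. For general compact complex manifolds, Stelzig \cite{Ste22} studied universal linear \emph{relations}. Our examples determine the linear inequalities in dimension three, and they constrain them in all higher dimensions.

\begin{thm}
\label{thm:ineq}
Let $n\geq 3$ and $\lambda_1,\dots,\lambda_n,c\in\mathbb{R}$. Suppose that $\sum_{j=1}^n\lambda_jb_j(X)\geq c$ for every compact complex $n$-fold $X$. Then $\lambda_{n-2},\lambda_{n-1},\lambda_n\geq 0$. In particular, when $n=3$ every coefficient $\lambda_j$ is nonnegative.
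\end{thm}

The proofs use the gluing construction of Donaldson and Friedman \cite{DF89}, which has a precursor in Kato's work on threefolds containing lines \cite{Kat85}. One removes neighborhoods of two rational curves with normal bundle $\O(1)\oplus\O(1)$ and identifies the two boundary components. In a connected twistor space or Schottky manifold, the standard curves used for this purpose are homologous, and each new loop brings two new classes in $H_3$. Our observation is that gluing curves in \emph{different} homology classes can instead remove a class from $H_2$ and leave $b_3$ unchanged. We produce enough such curves by blowing up $\PP^3$, using a device of Ionescu and Naie \cite{IN03}. Each loop then cancels one of the classes that were added in preparation for it.

\subsection{Extensions and complements}

We do not settle the construction problem when $b_2=0$. Our method cannot reach this case, because the curves we glue have degree $4$ with respect to $c_1$, and this persists in the resulting threefold. For example, we do not know whether a complex threefold can have the Betti numbers of a connected sum of $k\geq 2$ copies of $S^1\times S^5$.

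We also do not prescribe the diffeomorphism type. Thus Corollary~\ref{cor:main} confirms what Yau's question predicts for Betti numbers when $b_2>0$, but it does not answer that question.

Finally, Theorem~\ref{thm:ineq} says nothing about $\lambda_j$ for $j<n-2$. By the product argument of Section~\ref{sec:ineq}, the case of $\lambda_j$ would follow from a sequence of manifolds of dimension $n-j+1$ in which $b_1$ and its dual dominate all other Betti numbers.

\subsection{Outline}

Section~\ref{sec:prelim} recalls standard facts about blow-ups, rational curves and smoothings. Section~\ref{sec:gluing} describes the gluing construction and computes its effect on homology. Section~\ref{sec:classes} contains the main technical result (Theorem~\ref{thm:classes}), which provides disjoint curves suitable for gluing in prescribed homology classes. Theorems~\ref{thm:main}, \ref{thm:hodge} and~\ref{thm:ineq} are proved in Sections~\ref{sec:betti}, \ref{sec:hodge} and~\ref{sec:ineq}, respectively.

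\section{Preliminaries}
\label{sec:prelim}

Threefolds are smooth and connected. We write $\Theta_Y$ for the tangent sheaf of $Y$ and $N_C$ for the normal bundle of a submanifold $C$. Homology has integer coefficients unless we say otherwise.

\subsection{Blow-ups along curves}

Let $Y$ be a compact complex threefold and $C\subset Y$ a smooth compact curve, possibly disconnected. Let $\pi:\tY\to Y$ be the blow-up along $C$, with exceptional divisor $E$. Then $E$ is the bundle of lines in $N_C$, and $N_E$ is its tautological line bundle. Recall that
\begin{equation}
\label{eq:blowup}
\pi_1(\tY)\simeq\pi_1(Y),\qquad H_j(\tY)\simeq H_j(Y)\oplus H_{j-2}(C).
\end{equation}
Let $\Theta_{\tY}(-\log E)$ denote the sheaf of vector fields tangent to $E$.

\begin{lem}
\label{lem:blowup}
If $H^2(Y,\Theta_Y)=0$ and $H^1(C,N_C)=0$, then
\[
H^2(\tY,\Theta_{\tY})=0\quad\text{and}\quad H^2(\tY,\Theta_{\tY}(-\log E))=0.
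\]
\end{lem}

\begin{proof}
The bundle $N_E$ has degree $-1$ on the fibers of $E\to C$, so all of its cohomology vanishes. Hence $Q:=\pi^*N_C/N_E$ has the same cohomology as $N_C$. The standard exact sequence
\[
0\to\Theta_{\tY}\to\pi^*\Theta_Y\to Q\to 0
\]
(see \cite[Lemma 15.4]{Ful98}) therefore gives an exact sequence
\[
H^1(C,N_C)\to H^2(\tY,\Theta_{\tY})\to H^2(Y,\Theta_Y).
\]
This proves the first claim. The second follows from $0\to\Theta_{\tY}(-\log E)\to\Theta_{\tY}\to N_E\to 0$.
\end{proof}

We will also need the effect of a blow-up on a curve that meets the center.

\begin{lem}
\label{lem:strict}
Let $R\subset Y$ be a smooth curve that meets $C$ in finitely many points, with $T_pR\neq T_pC$ at each of them. Then the strict transform $\widetilde R\simeq R$ meets $E$ transversely, once over each point of $R\cap C$. Its normal bundle is the subsheaf of $N_R$ formed by the sections whose value at each $p\in R\cap C$ lies in the image of $T_pC$.
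\end{lem}

\begin{proof}
Near $p$, choose coordinates in which $R$ is the $x$-axis and $C$ is the $y$-axis. In the chart $(x,y,z')$ of $\tY$ with $z=xz'$, we have $\widetilde R=\{y=z'=0\}$ and $E=\{x=0\}$. Along $\widetilde R$, the differential of $\pi$ sends the normal frame $\partial_y,\partial_{z'}$ to $\partial_y,x\partial_z$.
\end{proof}

\subsection{Quasi-lines}
\label{subsec:quasi}

The following terminology is taken from \cite{BBI00}.

\begin{defn}
A \emph{quasi-line} in a complex threefold is a smooth rational curve $L$ with $N_L\simeq\O(1)\oplus\O(1)$.
\end{defn}

Suppose that $Y$ contains a quasi-line $L$. Then $c_1(Y)\cdot L=4$, so $c_1(Y)$ is not torsion. Since $H^1(L,N_L)=0$, Kodaira's stability theorem \cite{Kod63} shows that $L$ persists in small deformations of $Y$, and it remains a quasi-line because $\O(1)\oplus\O(1)$ is rigid. The deformations of $L$ within $Y$ are unobstructed and cover an open set, as $N_L$ is globally generated. On each of them $\Theta_Y$ is ample, so a holomorphic $1$-form vanishes along it. Consequently $H^0(Y,\Omega^1_Y)=0$.

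Now blow up $L$. The exceptional divisor is $E=L\times\PP^1$. Let $\sigma$ and $f$ be the classes in $H_2(E)$ of $L\times\{\mathrm{pt}\}$ and $\{\mathrm{pt}\}\times\PP^1$. The curve $L\times\{\mathrm{pt}\}$ corresponds to a subbundle $\O(1)\subset N_L$, so
\begin{equation}
\label{eq:degrees}
N_E\cdot\sigma=1,\qquad N_E\cdot f=-1.
\end{equation}

\subsection{Smoothing normal crossings}
\label{subsec:smoothing}

References for this subsection are \cite{Fri83} and \cite[Sections 3 and 4]{DF89}; for the deformation theory of compact complex spaces see \cite{Pal76}.

Let $\tY$ be a compact complex threefold. Let $E^+,E^-\subset\tY$ be disjoint smooth surfaces, possibly disconnected, and let $\psi:E^+\to E^-$ be a biholomorphism. Identifying $E^+$ with $E^-$ by $\psi$ gives a compact complex space $Z$ with normalization $\nu:\tY\to Z$. It has normal crossings along a smooth surface $D\simeq E^+$. Put $E=E^+\cup E^-$.

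\begin{prop}
\label{prop:smoothing}
Suppose that $N_{E^+}\otimes\psi^*N_{E^-}$ is trivial and that
\[
H^1(D,\O_D)=H^1(D,\Theta_D)=H^2(\tY,\Theta_{\tY}(-\log E))=0.
\]
Then there is a proper flat map $t:\X\to\Delta$ from a complex manifold to a disk, with central fiber $Z$, such that:
\begin{enumerate}
\item Near each point of $D$ there are coordinates $(u,v,z_1,z_2)$ on $\X$ with $t=uv$.
\item For small $t\neq 0$ the fiber $X_t$ is a compact complex threefold. It is diffeomorphic to the manifold obtained from $\tY$ by removing open tubular neighborhoods of $E^+$ and $E^-$, and identifying the resulting boundary circle bundles by a map that covers $\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
This is the argument of \cite{DF89}. Let $\mathcal T^i=\mathcal{E}xt^i(\Omega^1_Z,\O_Z)$. As $Z$ is locally a reduced hypersurface, $\mathcal T^i=0$ for $i\geq 2$. Moreover $\mathcal T^1\simeq N_{E^+}\otimes\psi^*N_{E^-}\simeq\O_D$.

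A derivation of $\O_Z$ is a pair of vector fields on the two local branches that are tangent to $D$ and agree along it. Thus there is an exact sequence
\[
0\to\mathcal T^0\to\nu_*\Theta_{\tY}(-\log E)\to\Theta_D\to 0,
\]
and the hypotheses give $H^2(Z,\mathcal T^0)=H^1(Z,\mathcal T^1)=0$. By the local-to-global spectral sequence, $\Ext^2(\Omega^1_Z,\O_Z)=0$ and the map
\[
\Ext^1(\Omega^1_Z,\O_Z)\to H^0(Z,\mathcal T^1)
\]
is surjective. The semiuniversal deformation of $Z$ therefore has a smooth base. That base contains a disk whose tangent vector maps to a nowhere vanishing section of $\mathcal T^1$. Over this disk, the family is given near a point of $D$ by $uv=t\,h(z_1,z_2,t)$ with $h$ nowhere zero. Absorbing $h$ into $u$ gives (i).

Statement (ii) is the usual description of the nearby fiber of a semistable degeneration without triple points \cite{Cle77}\cite{DF89}. Indeed, in a smooth tubular neighborhood of $D$ the function $t$ is the product pairing on $N_{E^+}\oplus\psi^*N_{E^-}$. For $0<|t|<\varepsilon^2$, the set $\{uv=t,\ |u|,|v|\leq\varepsilon\}$ is a cylinder joining the two circle bundles over $D$. Outside this neighborhood the family is smoothly trivial.
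\end{proof}

\section{Gluing along quasi-lines}
\label{sec:gluing}

Throughout this section, $Y$ is a compact complex threefold with $H^2(Y,\Theta_Y)=0$, and $L_1^+,L_1^-,\dots,L_k^+,L_k^-$ are pairwise disjoint quasi-lines in $Y$.

Let $\tY$ be the blow-up of $Y$ along these $2k$ curves. Denote the exceptional divisors by $E_i^\pm$, and their classes from Section~\ref{subsec:quasi} by $\sigma_i^\pm,f_i^\pm$. Choose biholomorphisms $\psi_i:E_i^+\to E_i^-$ that exchange the two rulings, so that
\begin{equation}
\label{eq:swap}
\psi_{i*}\sigma_i^+=f_i^-,\qquad\psi_{i*}f_i^+=\sigma_i^-.
\end{equation}
By \eqref{eq:degrees}, the line bundle $N_{E_i^+}\otimes\psi_i^*N_{E_i^-}$ has degree zero on both rulings, and hence is trivial. The groups $H^1(\O)$ and $H^1(\Theta)$ vanish on $\PP^1\times\PP^1$, and Lemma~\ref{lem:blowup} supplies the remaining hypothesis of Proposition~\ref{prop:smoothing}.

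We obtain a family $\X\to\Delta$. We say that a fiber $X=X_t$, with $t\neq 0$ sufficiently small, is obtained from $Y$ by \emph{gluing the pairs} $(L_i^+,L_i^-)$.

\begin{thm}
\label{thm:gluing}
Let $A\subset H_2(Y)$ be the subgroup generated by the classes $[L_i^+]-[L_i^-]$, and let $\rho$ be its rank. Then:
\begin{enumerate}
\item The group $\pi_1(X)$ is the free product of $\pi_1(Y)$ with a free group of rank $k$.
\item There is an isomorphism $H_2(X)\simeq H_2(Y)/A$.
\item We have $b_3(X)=b_3(Y)+2(k-\rho)$.
\item If $Y$ contains a quasi-line disjoint from all of the $L_i^\pm$, then $X$ contains a quasi-line.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Y^\circ$ be the complement in $Y$ of small open tubular neighborhoods of the $L_i^\pm$, and let $\Sigma_i^\pm$ be its boundary components. The manifold $\Sigma_i^\pm$ is an $S^3$-bundle over $L_i^\pm$. It is also the circle bundle of $N_{E_i^\pm}$ over $E_i^\pm$. By Proposition~\ref{prop:smoothing}, $X$ is obtained from $Y^\circ$ by identifying each $\Sigma_i^+$ with $\Sigma_i^-$ through a map that covers $\psi_i$.

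The curves have real codimension four. Hence $Y^\circ$ is connected, and its inclusion in $Y$ induces isomorphisms on $\pi_1$ and $H_2$. Each $\Sigma_i^\pm$ is simply connected, so (i) follows from van Kampen's theorem.

For (ii), the Gysin sequence of the circle bundle identifies $H_2(\Sigma_i^\pm)$ with the kernel of the Euler class on $H_2(E_i^\pm)$. By \eqref{eq:degrees}, this kernel is generated by $\sigma_i^\pm+f_i^\pm$. By \eqref{eq:swap}, the gluing map takes the generator for $\Sigma_i^+$ to the generator for $\Sigma_i^-$. In $H_2(Y)$ these generators map to $[L_i^+]$ and $[L_i^-]$. The Mayer--Vietoris sequence of the self-gluing is
\[
\bigoplus_i H_2(\Sigma_i^+)\to H_2(Y^\circ)\to H_2(X)\to\bigoplus_i H_1(\Sigma_i^+)=0,
\]
where the first map is the difference of the two inclusions. Its image is $A$, which proves (ii).

Each $\Sigma_i^\pm$ has Euler characteristic zero, so $\chi(X)=\chi(Y^\circ)=\chi(Y)-4k$. For a closed connected oriented $6$-manifold we have $\chi=2-2b_1+2b_2-b_3$. Substituting $b_1(X)=b_1(Y)+k$ and $b_2(X)=b_2(Y)-\rho$ gives (iii).

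Finally, a quasi-line as in (iv) lies in the smooth locus of the central fiber, where $\X\to\Delta$ is a submersion. It therefore persists in the nearby fibers.
\end{proof}

\begin{example}
Take $Y=\PP^3$ and $2k$ disjoint lines. Then $\rho=0$ and $X$ has Betti numbers $(k,1,2k)$, as does a Schottky quotient of rank $k$.
\end{example}

\section{Quasi-lines in prescribed homology classes}
\label{sec:classes}

To apply Theorem~\ref{thm:gluing} with $\rho=k$, we need a threefold that contains many homologically independent quasi-lines.

Let $Y$ be the blow-up of $\PP^3$ along disjoint smooth connected curves $C_1,\dots,C_r$. Then $H_2(Y)$ has a basis $\ell,e_1,\dots,e_r$. Here $\ell$ is the class of a line that misses the centers, and $e_j$ is the class of a fiber of the exceptional divisor over $C_j$.

\begin{thm}
\label{thm:classes}
Fix $r\geq 1$ and integers $g_1,\dots,g_r\geq 0$. For $\alpha$ in a finite index set, let $d_\alpha\geq 1$ and $a_{\alpha 1},\dots,a_{\alpha r}\geq 0$ be integers with
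\[
a_{\alpha 1}+\dots+a_{\alpha r}=4(d_\alpha-1).
\]
Then there are disjoint smooth connected curves $C_j\subset\PP^3$ of genus $g_j$ such that their blow-up $Y$ has the following properties:
\begin{enumerate}
\item $H^2(Y,\Theta_Y)=0$.
\item There are pairwise disjoint quasi-lines $L_\alpha\subset Y$ with $[L_\alpha]=d_\alpha\ell-\sum_j a_{\alpha j}e_j$.
\end{enumerate}
\end{thm}

We will choose the rational curves first and then fit the centers to them. This takes two lemmas. The first is the device by which quasi-lines are produced in \cite{IN03}.

\begin{lem}
\label{lem:elementary}
Let $R\subset\PP^3$ be a smooth rational curve of degree $d$, and let $p_1,\dots,p_{4d-4}$ be distinct points of $R$. Then there are lines $\tau_i\subset(N_R)_{p_i}$ such that the sheaf of sections of $N_R$ whose value at each $p_i$ lies in $\tau_i$ is isomorphic to $\O(1)\oplus\O(1)$.
\end{lem}

\begin{proof}
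The bundle $N_R$ has degree $4d-2$ and is a quotient of $\O_{\PP^3}(1)^{\oplus 4}|_R$. Hence $N_R\simeq\O(a)\oplus\O(b)$ with $a\geq b\geq 1$ and $a+b=4d-2$.

Taking $\tau_1$ to be the fiber of the summand $\O(b)$ at $p_1$ gives the subsheaf $\O(a-1)\oplus\O(b)$. This subsheaf agrees with $N_R$ at the remaining points. We may thus repeat the operation at $p_2,p_3,\dots$, each time lowering a summand of maximal degree. After $a+b-2=4d-4$ steps both summands have degree one.
\end{proof}

\begin{lem}
\label{lem:interpolation}
Let $B\subset\PP^3$ be a closed algebraic set of dimension at most one. Let $p_1,\dots,p_s\in B$ be distinct points, and choose a line in each $T_{p_i}\PP^3$. Then for every $g\geq 0$ there is a smooth connected curve $C\subset\PP^3$ of genus $g$ such that $C\cap B=\{p_1,\dots,p_s\}$, the tangent lines of $C$ at the $p_i$ are the chosen ones, and $H^1(C,N_C)=0$.
\end{lem}

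\begin{proof}
Take an abstract curve $C$ of genus $g$, distinct points $x_1,\dots,x_s\in C$, and a line bundle $M$ of degree at least $2g+2s+1$. Then $M_0=M(-2\sum x_i)$ is very ample and has vanishing $H^1$. We can therefore prescribe the $1$-jets of a section of $M$ at all of the $x_i$.

Choose $1$-jets of four sections at each $x_i$ so that the corresponding germ of a map to $\PP^3$ is an immersion sending $x_i$ to $p_i$ with the chosen tangent line. The quadruples $F\in H^0(C,M)^4$ with these jets form an affine space $\mathbb A$ modeled on $H^0(C,M_0)^4$.

Put $C'=C\setminus\{x_1,\dots,x_s\}$. Since $M_0$ is very ample, evaluation on any length two subscheme of $C'$ is a surjective affine map on $\mathbb A$. This gives the following codimension counts in $\mathbb A$:
\begin{itemize}
\item For $x\in C'$, the condition that $F(x)$ be zero or lie in the cone over $B$ has codimension at least two.
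\item For distinct $x,y\in C'$, the condition that $F(x)$ and $F(y)$ be linearly dependent has codimension three.
\item For $x\in C'$, the condition that the $1$-jet of $F$ at $x$ have rank at most one has codimension three.
\end{itemize}
These conditions depend on one, two and one parameters, respectively. A general $F\in\mathbb A$ thus satisfies none of them. Such an $F$ defines an immersion $C\to\PP^3$ that is injective on $C'$ and sends $C'$ into $\PP^3\setminus B$. It is an embedding with the required incidence properties.

Finally, $N_C$ is a quotient of $M^{\oplus 4}$ and $H^1(C,M)=0$. Since $C$ is a curve, $H^1(C,N_C)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
There are smooth rational curves of every degree in $\PP^3$, and general projective translates of finitely many curves are pairwise disjoint. So we can choose disjoint smooth rational curves $R_\alpha$ of degrees $d_\alpha$.

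On $R_\alpha$ choose $4d_\alpha-4$ distinct points, together with normal lines as in Lemma~\ref{lem:elementary}. Lift each normal line to a line in the tangent space of $\PP^3$; this lift is not tangent to $R_\alpha$. Label the points so that $a_{\alpha j}$ of those on $R_\alpha$ have label $j$.

We construct $C_1,\dots,C_r$ in turn. To obtain $C_j$, apply Lemma~\ref{lem:interpolation} with $g=g_j$, with the points labeled $j$ and their chosen lines, and with
\[
B=\bigcup_\alpha R_\alpha\cup C_1\cup\dots\cup C_{j-1}.
\]
The earlier centers meet $\bigcup R_\alpha$ only in points with smaller labels. Hence $C_j$ is disjoint from them.

Since $H^2(\PP^3,\Theta_{\PP^3})=0$, Lemma~\ref{lem:blowup} gives (i). Let $L_\alpha$ be the strict transform of $R_\alpha$. These curves are pairwise disjoint, and they are quasi-lines by Lemmas~\ref{lem:strict} and~\ref{lem:elementary}. The curve $L_\alpha$ has degree $d_\alpha$ on the hyperplane class and degree $a_{\alpha j}$ on the $j$-th exceptional divisor. That divisor has degree $-1$ on $e_j$, and degree zero on the other basis elements. This gives the class in (ii).
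\end{proof}

\section{Realizing Betti numbers}
\label{sec:betti}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $k\geq 1$. Write $T=\bigoplus_{i=1}^k\Z/n_i$ with $n_i\geq 1$, and put $r=k+m-1\geq k$. We apply Theorem~\ref{thm:classes} with $g_1=l$ and $g_2=\dots=g_r=0$ to the following $2k+1$ classes:
\begin{align*}
[L_0]&=\ell,\\
[L_1^+]&=(n_1+1)\ell-4n_1e_1, & [L_1^-]&=\ell,\\
[L_i^+]&=(n_i+1)\ell-3n_ie_1-n_ie_i, & [L_i^-]&=(n_i+1)\ell-4n_ie_1\qquad(2\leq i\leq k).
\end{align*}
Each of them satisfies the numerical hypothesis of that theorem. By \eqref{eq:blowup}, the resulting threefold $Y$ is simply connected, with $H_2(Y)\simeq\Z^{k+m}$ and $b_3(Y)=2l$.

Set $\kappa_1=\ell-4e_1$, and $\kappa_j=e_1-e_j$ for $2\leq j\leq r$. Then $e_1,\kappa_1,\dots,\kappa_r$ is a basis of $H_2(Y)$, and
\begin{equation}
\label{eq:differences}
[L_i^+]-[L_i^-]=n_i\kappa_i\qquad(1\leq i\leq k).
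\end{equation}
Let $X$ be obtained by gluing the pairs $(L_i^+,L_i^-)$. In Theorem~\ref{thm:gluing} we have $\rho=k$. It follows that $\pi_1(X)$ is free of rank $k$, that $H_2(X)\simeq\Z^m\oplus T$, and that $b_3(X)=2l$. The curve $L_0$ gives a quasi-line in $X$, so $c_1(X)$ is not torsion.

It remains to treat $k=0$, where $T$ is trivial and standard examples suffice. If $m\geq 2$, blow up $\PP^3$ along $m-1$ disjoint smooth connected curves whose genera add up to $l$.

If $m=1$, we use a Moishezon threefold of a familiar type (compare \cite{Kol91}). Let $Q\subset\PP^4$ be a smooth quadric and $S\simeq\PP^1\times\PP^1$ a smooth hyperplane section. Let $C\subset S$ be a smooth curve of bidegree $(2,l+1)$, which has genus $l$. In the blow-up $Q'$ of $Q$ along $C$, the strict transform of $S$ has normal bundle
\[
N_S(-C)\simeq\O(-1,-l).
\]
This has degree $-1$ on the fibers of one ruling. By the theorem of Fujiki and Nakano \cite{FN71}, $Q'$ is the blow-up of a compact complex threefold $X$ along a smooth rational curve. Applying \eqref{eq:blowup} to both blow-ups shows that $X$ is simply connected, with $H_2(X)\simeq\Z$ and $b_3(X)=2l$.

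In both cases with $k=0$, the threefold $X$ is bimeromorphic to $\PP^3$. Hence $c_1c_2=24\chi(\O_X)=24$, and $c_1(X)$ is not torsion.
\end{proof}

Corollary~\ref{cor:main} follows by taking $T=0$. Its necessary conditions were explained in the introduction.

\begin{example}
For $k=m=1$ and $T=0$, the construction blows up one curve of genus $l$ that meets a conic in four points, and then glues that conic to a line. The result has Betti numbers $(1,1,2l)$.
\end{example}

\begin{example}
For $m=1$, $l=0$ and $T=0$, we obtain for each $k$ a complex threefold with the fundamental group and integral homology groups of $\PP^3\,\#\,k(S^1\times S^5)$. Its Euler characteristic is $4-2k$.
\end{example}

\section{Hodge numbers}
\label{sec:hodge}

We now prove Theorem~\ref{thm:hodge} for the threefolds of Section~\ref{sec:betti}.

When $k=0$ they are bimeromorphic to $\PP^3$. They therefore satisfy the $\partial\bar\partial$-lemma \cite{DGMS75} and have no nonzero holomorphic forms of positive degree. The Hodge decomposition then gives the result.

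Assume from now on that $k\geq 1$, and keep the notation of Sections~\ref{sec:gluing} and~\ref{sec:betti}. Thus $X$ is a smoothing of the space $Z$, whose normalization is $\nu:\tY\to Z$ and whose double locus $D$ consists of $k$ copies of $\PP^1\times\PP^1$. The projective threefold $\tY$ is obtained from $\PP^3$ by blowing up $r+2k$ curves of total genus $l$. Hence $H^q(\tY,\O)=0$ for $q>0$, and
\begin{equation}
\label{eq:hodgeY}
\big(h^{1,0},h^{1,1},h^{1,2},h^{1,3}\big)(\tY)=(0,\,3k+m,\,l,\,0).
\end{equation}

The independence of the classes \eqref{eq:differences} enters through the following lemma.

\begin{lem}
\label{lem:surjective}
The difference of the restrictions to the two branches, $H^2(\tY,\C)\to H^2(D,\C)$, is surjective.
\end{lem}

\begin{proof}
We show that the dual map is injective. By \eqref{eq:swap}, it sends $\sum_i(x_i\sigma_i^++y_if_i^+)$ to
\[
\sum_i x_i(\sigma_i^+-f_i^-)+y_i(f_i^+-\sigma_i^-)\in H_2(\tY,\C).
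\]
Suppose that this class vanishes. Intersecting it with $E_i^+$ and using \eqref{eq:degrees} gives $x_i=y_i$. Pushing it forward to $Y$ then gives $\sum_i x_i([L_i^+]-[L_i^-])=0$. By \eqref{eq:differences}, every $x_i$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hodge}]
We bound the Hodge numbers from above by semicontinuity, and from below by the Betti numbers.

Consider first the exact sequence
\[
0\to\O_Z\to\nu_*\O_{\tY}\to\O_D\to 0.
\]
The last map is the difference of the two restrictions, and it kills the constants. Thus $h^q(Z,\O_Z)=1,k,0,0$ for $q=0,1,2,3$. By semicontinuity,
\begin{equation}
\label{eq:bound0}
h^{0,1}(X)\leq k,\qquad h^{0,2}(X)=h^{0,3}(X)=0.
\end{equation}

Next, the sheaf $\Omega^1_{\X/\Delta}(\log Z)$ is locally free on $\X$ and restricts to $\Omega^1_X$ on $X$. Let $\Lambda$ be its restriction to $Z$. In the coordinates of Proposition~\ref{prop:smoothing}(i), it has the basis
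\[
\eta=\frac{du}{u}=-\frac{dv}{v},\qquad dz_1,\qquad dz_2.
\]
Let $\Lambda_0\subset\Lambda$ be the image of $\Omega^1_Z$, which is generated by $u\eta$, $v\eta$, $dz_1$ and $dz_2$. Its sections are the pairs of $1$-forms on the two branches that have the same pullback to $D$. Taking the residue on the branch containing $E^+$ identifies $\Lambda/\Lambda_0$ with $\O_D$. So there are exact sequences (compare \cite{Fri83})
\[
0\to\Lambda_0\to\nu_*\Omega^1_{\tY}\to\Omega^1_D\to 0,
\qquad
0\to\Lambda_0\to\Lambda\to\O_D\to 0.
\]

The only nonzero cohomology group of $\Omega^1_D$ is $H^1(D,\Omega_D^1)\simeq\C^{2k}$. Since $H^2(\tY,\C)=H^1(\tY,\Omega^1_{\tY})$, Lemma~\ref{lem:surjective} shows that the latter group surjects onto it. The first sequence and \eqref{eq:hodgeY} now give
\[
h^q(Z,\Lambda_0)=0,\ k+m,\ l,\ 0\qquad(q=0,1,2,3).
\]
The only nonzero cohomology group of $\O_D$ is $H^0(D,\O_D)\simeq\C^k$. The second sequence therefore gives
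\[
h^2(Z,\Lambda)=l,\qquad h^3(Z,\Lambda)=0,\qquad\chi(Z,\Lambda)=l-m.
\]
By semicontinuity and the constancy of the Euler characteristic, we get $h^{1,2}(X)\leq l$, $h^{1,3}(X)=0$ and $\chi(X,\Omega^1_X)=l-m$. We also have $h^{1,0}(X)=0$, because $X$ contains a quasi-line. Hence
\begin{equation}
\label{eq:bound1}
h^{1,1}(X)=h^{1,2}(X)-l+m\leq m.
\end{equation}

Serre duality gives $h^{2,0}=h^{1,3}=0$, $h^{3,0}=h^{0,3}=0$ and $h^{2,1}=h^{1,2}$. The Fr\"olicher inequalities $b_j\leq\sum_{p+q=j}h^{p,q}$ for $j=1,2,3$ thus read
\[
k\leq h^{0,1},\qquad m\leq h^{1,1},\qquad 2l\leq 2h^{1,2}.
\]
By \eqref{eq:bound0}, \eqref{eq:bound1} and the bound $h^{1,2}\leq l$, all three are equalities. Serre duality determines the remaining entries of the table. The Hodge numbers in each total degree add up to the Betti number, so the Fr\"olicher spectral sequence degenerates at $E_1$.
\end{proof}

\section{Inequalities in higher dimensions}
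\label{sec:ineq}

Write $P_X(s)=\sum_j b_j(X)s^j$ for the Poincar\'e polynomial of $X$.

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
For $d\geq 1$, let $V_N^d\subset\PP^{d+1}$ be a smooth hypersurface of degree $N$. Its middle Betti number tends to infinity with $N$, while its other Betti numbers are at most one. Let $V_N^0$ be a point. In all cases
\[
P_{V_N^d}(s)/b_d(V_N^d)\longrightarrow s^d\qquad(N\to\infty).
\]
Let $X_N$ be a threefold with Betti numbers $(N,1,0)$, as provided by Theorem~\ref{thm:main}. Then $P_{X_N}(s)/N\to s+s^5$.

Consider the three sequences of $n$-folds
\[
V_N^n,\qquad V_N^{n-1}\times\PP^1,\qquad V_N^{n-3}\times X_N.
\]
By the K\"unneth formula, after division by suitable constants tending to infinity, their Poincar\'e polynomials converge respectively to
\[
s^n,\qquad s^{n-1}+s^{n+1},\qquad s^{n-2}+s^{n+2}.
\]
Apply the assumed inequality to each sequence, divide by these constants, and pass to the limit. This gives $\lambda_n\geq 0$, $\lambda_{n-1}\geq 0$ and $\lambda_{n-2}\geq 0$.
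\end{proof}

\begin{remark}
The first two sequences consist of projective manifolds, so only the third is new. It shows that the K\"ahler inequality $b_{n-2}\leq b_n$ cannot be repaired for general compact complex manifolds by enlarging its right side to any affine function of the Betti numbers $b_j$ with $j\leq n$ and $j\neq n-2$.
\end{remark}

\end{document}
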